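\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,enumerate}
\usepackage{geometry}
\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\im}{\sqrt{-1}}
\newcommand{\ddbar}{\im\,\de\db}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Metric completion of K\"ahler currents]{Metric Completion of K\"ahler Currents on Normal Spaces and the Conical K\"ahler-Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on any compact normal K\"ahler space, the metric completion of a generically smooth K\"ahler current with bounded potentials and $L^p$ volume density, $p>1$, is homeomorphic to the space. Nothing is assumed about the singularities, the curvature, or the modulus of continuity of the potential. The same holds for Gromov-Hausdorff limits of such metrics, collapsed or not. As an application, we identify the topology of the limits at finite time non-collapsing singularities of the conical K\"ahler-Ricci flow, in every dimension and without symmetry. An example on Hilbert modular surfaces shows that the theorem fails for metrics which are only dominated by potentials with $\log\log$ poles.
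\end{abstract}

\maketitle

\section{Introduction}

Complex Monge-Amp\`ere equations with $L^p$ density have bounded solutions on every compact normal K\"ahler space \cite{Ko,EGZ}. In geometric situations the solution is a smooth K\"ahler metric on a Zariski open set, and its completion is a metric space. A basic problem is to decide whether this metric space is the complex space one started with. The difficulty is that a singular point could be replaced by many points, one for each way of approaching it.

The problem is central to the program of Song-Tian \cite{SoTi}, in which the K\"ahler-Ricci flow should realize the contractions of the minimal model program as metric limits. For the smooth flow this was proved on surfaces by Song-Weinkove \cite{SoWe}, and recently at the first singular time in all dimensions by Jian-Song \cite{JS}, using their Type I scalar curvature bound (see also \cite{LiZh}, and \cite{LTZ} for infinite time). For the conical flow, Edwards \cite{E} found the first contraction of a cone divisor, on Hirzebruch surfaces with Calabi symmetry. He conjectured that at any non-collapsing singularity on a surface the flow converges to the completion of the limiting metric, and that this completion is homeomorphic to the contraction given by the log minimal model program.

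For general singular metrics, Guo-Phong-Song-Sturm \cite{GPSS1,GPSS2} proved that the completion is compact, under an integral bound on the density and with no curvature hypothesis. Its topology has been determined in two situations. In the first, the singularities are log terminal and the Ricci curvature is bounded below, and one uses RCD theory and holomorphic sections \cite{Sz,GSS2}. In the second, the potential is H\"older continuous. Then the distance is H\"older continuous, by Y.~Li \cite{Li} on manifolds and by Guo-Song-Sturm \cite{GSS1} on normal spaces, and the homeomorphism follows if the metric dominates a K\"ahler form. On manifolds a Dini type condition is enough \cite{GGZ,Vu}. No such estimate for the potential is available on a general normal space.

Our purpose is to show that none is needed. All spaces below are connected.

\begin{thm}\label{main}
Let $(Y,\omega_Y)$ be a compact normal K\"ahler space of dimension $n$. Let $\omega=\omega_Y+\ddbar\varphi$ be a positive current, with $\varphi$ bounded, which is a smooth K\"ahler metric on a dense Zariski open set $Y^\circ\subseteq Y_{\mathrm{reg}}$. Suppose that for some $p>1$ and $c>0$,
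\[
 \omega^n=f\omega_Y^n \ \text{ with } f\in L^p(\omega_Y^n),\qquad \omega\geq c\,\omega_Y .
\]
Then the identity of $Y^\circ$ extends to a homeomorphism from the metric completion of $(Y^\circ,\omega)$ onto $Y$.
\end{thm}

We deduce this from a statement about degenerating sequences. Let $(X,\omega_X)$ be a compact K\"ahler manifold of dimension $n$, and let $dV=\omega_X^n$ have total mass one. Let
\[
 \pi:X\to Y
\]
be a surjective holomorphic map with connected fibers onto a compact normal K\"ahler space $(Y,\omega_Y)$ of dimension $m\geq1$. Cutting off local holomorphic embeddings gives an embedding of $Y$ in a real Euclidean space, and we write $|y-y'|$ for the resulting distance.

\begin{defn}\label{adm}
Let $p>1$ and $A\geq1$. A closed positive $(1,1)$-current $\omega$ on $X$ is \emph{$(p,A)$-admissible} if:
\begin{enumerate}[(a)]
\item $\omega=\theta+\ddbar\varphi$, where $\varphi$ is bounded and $\theta$ is a smooth closed form with $0\leq\theta\leq A\omega_X$ and $V=\int_X\theta^n>0$;
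\item $\omega$ is a smooth K\"ahler metric on the complement $X_\omega$ of a proper analytic subset;
\item $\omega^n=Vf\,dV$ with $\|f\|_{L^p(dV)}\leq A$;
\item the length distance $d_\omega$ of $(X_\omega,\omega)$ satisfies $|\pi(x)-\pi(x')|\leq A\,d_\omega(x,x')^{1/A}$.
\end{enumerate}
\end{defn}

If $\omega\geq c\,\pi^*\omega_Y$, which is what a Schwarz lemma provides, then (d) holds with $A$ depending only on $c$ and the background data. The volume $V$ may be arbitrarily small.

\begin{thm}\label{seq}
Let $\omega_j$ be $(p,A)$-admissible currents with $[\omega_j]\to[\pi^*\omega_Y]$. After passing to a subsequence, there is a metric $d$ on $Y$, inducing its usual topology, such that
\[
 \sup_{x,x'\in X_{\omega_j}}\big|d_{\omega_j}(x,x')-d(\pi(x),\pi(x'))\big|\to0 .
\]
In particular, every Gromov-Hausdorff limit of the completions of $(X_{\omega_j},\omega_j)$ is homeomorphic to $Y$.
\end{thm}

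For isolated singularities and smooth data, condition (d) is automatic.

\begin{cor}\label{isolated}
Let $(Y,\omega_Y)$ be a compact normal K\"ahler space with isolated singularities, for instance any compact normal K\"ahler surface. Let $F$ be smooth, and let $\omega=\omega_Y+\ddbar\varphi$ solve $\omega^n=e^F\omega_Y^n$ with $\varphi$ bounded. Then the metric completion of $(Y_{\mathrm{reg}},\omega)$ is homeomorphic to $Y$.
\end{cor}

We now turn to the flow. Let $D=\sum\beta_iD_i$ have simple normal crossing support, also denoted $D$, and real weights $0<\beta_i<1$. Let $\omega(t)$ solve the conical K\"ahler-Ricci flow
\begin{equation}\label{flow}
 \frac{\de}{\de t}\omega=-\Ric(\omega)+2\pi\sum_i\beta_i[D_i]
\end{equation}
on $[0,T)$ with $T<\infty$, in the sense recalled in Section 5. Suppose that the limiting class has positive volume and equals $[\pi^*\omega_Y]$ for a bimeromorphic morphism $\pi:X\to Y$ as above. When the volume is positive, such a contraction is supplied by the base point free theorem, proved for K\"ahler classes by Hacon-Xie \cite{HX}. Let $E$ be the exceptional set of $\pi$.

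\begin{thm}\label{flowthm}
In this situation the following hold.
\begin{enumerate}[(i)]
\item As $t\to T^-$, $\omega(t)$ converges in $C^\infty_{\mathrm{loc}}(X\setminus(D\cup E))$ to a K\"ahler metric $\omega_T$, and $\pi$ induces a homeomorphism from its completion $(\overline X,d_T)$ onto $Y$.
\item Every sequence $t_j\to T^-$ has a subsequence along which $(X,\omega(t_j))$ converges in the Gromov-Hausdorff sense to a metric space homeomorphic to $Y$. The convergence is realized by $\pi$.
\item If $\pi(D\cup E)$ is finite, then $(X,\omega(t))$ converges to $(\overline X,d_T)$ as $t\to T^-$.
\end{enumerate}
\end{thm}

Parts (\textit{i}) and (\textit{ii}) prove the topological assertion of Edwards' conjecture, in every dimension. Part (\textit{iii}) removes the symmetry from his contraction theorem. We do not prove that the limit metric equals $d_T$ when $\pi(D\cup E)$ is infinite. The further prediction in \cite{E} that the contracted curves are disjoint is false (Proposition \ref{chain}).

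\begin{remark}
The estimates of \cite{Li,GGZ,GSS1} add up the oscillation of a distance function over all scales, which is why they need a modulus of continuity. We use only the scales between $r$ and a fixed power $r^N$. Over this range a merely bounded potential allows an oscillation of only $o(1)$. Non-collapsing shows that each limiting value of a distance function at $y\in Y$ is already visible in this range. It follows that there are finitely many limiting values at $y$, and connectedness leaves only one.

The non-collapsing estimate is due to \cite{GPSS1,GPSS2}, and the device of pushing the metric forward by a finite projection is taken from \cite{GSS1}. The new step is the counting argument in Proposition \ref{finite}.
\end{remark}

The paper is arranged as follows. Section 2 treats non-collapsing for admissible currents. Section 3 contains the local estimate, and in Section 4 we prove Theorems \ref{main} and \ref{seq} and Corollary \ref{isolated}. In Section 5 we apply these results to the flow. Section 6 gives two examples.

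\section{Volume non-collapsing for admissible currents}

We use the following form of Ko\l odziej's estimate \cite{Ko}. Existence is proved in \cite{EGZ}, and the uniformity of the constant in \cite[Theorem 1.1]{DGG}.

\begin{thm}\label{kol}
Let $\theta$ be as in Definition \ref{adm}(a), and let $f\geq0$ satisfy $\int f\,dV=1$ and $\|f\|_{L^p(dV)}\leq A'$ with $p>1$. There is a unique bounded $\theta$-plurisubharmonic function $\psi$ with $(\theta+\ddbar\psi)^n=Vf\,dV$ and $\sup\psi=0$. Moreover $\psi\geq-C(X,\omega_X,p,A,A')$.
\end{thm}

The next estimate is essentially that of Guo-Phong-Song-Sturm \cite{GPSS1,GPSS2}; see also Guedj-T\^o \cite{GT} and Nguyen-Vu \cite{NV}. Since our hypotheses differ slightly from theirs, we give a proof, using an auxiliary Monge-Amp\`ere equation as they do.

\begin{prop}\label{noncollapse}
There are $c,C,N>0$, depending only on $X,\omega_X,p,A$, such that every $(p,A)$-admissible $\omega$ satisfies $\mathrm{diam}(X_\omega,d_\omega)\leq C$ and
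\[
 \int_{B_\omega(x,r)}dV\geq c\,r^N\qquad\text{for all }x\in X_\omega,\ 0<r\leq1 .
\]
\end{prop}

\begin{proof}
Let $\mu=f\,dV$, a probability measure carried by $X_\omega$, and put $q=\frac{2n}{2n-1}$. We claim that
\begin{equation}\label{sob}
 \|g^2\|_{L^q(\mu)}\leq C\int(|\de g|_\omega^2+g^2)\,d\mu
\end{equation}
for every bounded $d_\omega$-Lipschitz function $g$ on $X_\omega$.

Take $h\geq0$ with $\|h\|_{L^{2n}(\mu)}\leq1$, and set $b=1-\int h^nd\mu\in[0,1]$. By H\"older's inequality, $(h^n+b)f$ is uniformly bounded in $L^{p'}(dV)$, where $\frac1{p'}=\frac12+\frac1{2p}<1$. Let $\psi$ solve
\[
 (\theta+\ddbar\psi)^n=(h^n+b)\,\omega^n .
\]
Theorem \ref{kol} bounds the oscillations of $\varphi$ and $\psi$. After adding a constant, $w=\varphi-\psi$ therefore satisfies $1\leq w\leq C$. The mixed Monge-Amp\`ere inequality \cite{Di} gives $(\theta+\ddbar\psi)\wedge\omega^{n-1}\geq h\,\omega^n$. With $\Delta_\omega=\tr_\omega\ddbar$, this reads
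\[
 -\Delta_\omega w\geq n(h-1)\quad\text{weakly on }X_\omega .
\]
Bounded quasi-plurisubharmonic functions lie in $W^{1,2}_{\mathrm{loc}}$. So if $g$ has compact support in $X_\omega$, we may test with $g^2/w$ and obtain
\[
 n\int(h-1)\frac{g^2}w\,d\mu\leq\int\Big(2\frac{|g|}w|\de w|_\omega|\de g|_\omega-\frac{g^2}{w^2}|\de w|_\omega^2\Big)d\mu\leq\int|\de g|^2_\omega\,d\mu .
\]
Taking the supremum over $h$ proves \eqref{sob} for such $g$.

To remove the support condition, choose a quasi-plurisubharmonic $\rho\leq-1$ which is smooth on $X_\omega$ and tends to $-\infty$ along its complement. Then $\xi=-\log(-\rho)$ is quasi-plurisubharmonic, and $\im\,\de\xi\wedge\db\xi\leq C'\omega_X+\ddbar\xi$ on $X_\omega$ for some $C'$. The mass of $(C'\omega_X+\ddbar\max(\xi,-k))\wedge\omega^{n-1}$ does not depend on $k$, so $\int|\de\xi|_\omega^2d\mu<\infty$. The cutoffs $\eta_k=(1+\xi/k)_+$ thus increase to $1$ and satisfy $\int|\de\eta_k|^2_\omega d\mu\to0$. Applying \eqref{sob} to $\eta_kg$ and letting $k\to\infty$ proves the claim.

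Now let $a(r)=\mu(B_\omega(x,r))$. Taking $g=(r-d_\omega(x,\cdot))_+$ gives
\[
 a(r)\geq c\,r^2a(r/2)^{1/q}\qquad(r\leq 1).
\]
Since $\omega$ is smooth near $x$, we have $a(2^{-k}r)^{1/q^k}\to1$. Iterating, and using $\sum_{i\geq0}q^{-i}=2n$, we get $a(r)\geq c\,r^{4n}$. As $\mu$ has mass one and $X_\omega$ is connected, this bounds the diameter. Finally, $\mu(B)\leq A(\int_BdV)^{1-1/p}$ for every Borel set $B$, which gives the stated inequality.
\end{proof}

\section{Estimates near a singular point}

A function $u$ which is $1$-Lipschitz for a K\"ahler metric $\omega$ satisfies $\im\,\de u\wedge\db u\leq\omega$. Inequalities of this kind define the complex Sobolev space of Dinh-Sibony \cite{DS}. The left side is convex in $u$, so the inequality survives convolution and weak limits in $W^{1,2}$.

We begin on the balls $B_r\subseteq\CC^m$ centered at the origin. Fix a smooth radial $\chi\geq0$ with support in $B_1$ and integral one, and write
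\[
 w_t(z)=\int w(z+t\zeta)\chi(\zeta)\,d\zeta .
\]
The following lemma is related to the Moser-Trudinger inequality of Dinh-Marinescu-Vu \cite{DMV}, but has an elementary proof. We write $|S|$ for Lebesgue measure.

\begin{lem}\label{euclid}
Let $v$ be a bounded plurisubharmonic function on $B_1$, and let $w\in W^{1,2}_{\mathrm{loc}}(B_1)$ be real valued with $\im\,\de w\wedge\db w\leq\ddbar v$. Then for every $N$,
\[
 \lim_{r\to0}\ \sup\Big\{\Big|\frac1{|S|}\int_Sw-w_r(0)\Big|\ :\ S\subseteq B_r,\ |S|\geq r^N\Big\}=0 .
\]
\end{lem}

\begin{proof}
Put $\nu(z,t)=t^{2-2m}\int_{B(z,t)}\Delta v$ and $\nu(t)=\nu(0,t)$. Up to a dimensional constant, $\nu(z,t)$ is the derivative in $\log t$ of the mean of $v$ over $\de B(z,t)$. It is nonnegative and nondecreasing in $t$. The mean $M(t)$ of $v$ over $\de B_t$ is monotone and bounded, so
\begin{equation}\label{lelong}
 \nu(r)\log\frac1r\leq C\big(M(\sqrt r)-M(r)\big)\to0\qquad\text{as }r\to0 .
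\end{equation}

Next we claim that, with $\tau=\log t$,
\begin{equation}\label{convex}
 (\de_\tau w_t)^2\leq\de_\tau^2v_t .
\end{equation}
Convolving $w$ and $v$ with the same kernel and passing to the limit, we may assume that both are smooth. For fixed $z$ and $\zeta$, consider
\[
 F(\lambda)=w(z+e^\lambda\zeta),\qquad G(\lambda)=v(z+e^\lambda\zeta),\qquad\lambda=\tau+\im\,\sigma .
\]
The hypothesis gives $F_\tau^2\leq G_{\tau\tau}+G_{\sigma\sigma}$. Integrate against $\chi(\zeta)\,d\zeta$. The term $G_{\sigma\sigma}$ integrates to zero by rotation invariance, and the Cauchy-Schwarz inequality gives \eqref{convex}.

Let $r<1/8$, $s=r^{N+1}$ and $z\in B_r$. For $t\leq r$ we have $0\leq\de_\tau v_t(z)\leq C\nu(z,r)\leq C\nu(2r)$. Hence \eqref{convex} gives
\[
 |w_s(z)-w_r(z)|^2\leq\log\frac rs\int_{\log s}^{\log r}\de_\tau^2v_t(z)\,d\tau\leq CN\,\nu(2r)\log\frac1r .
\]
Also $|\nabla w_r|^2\leq\Delta v_r\leq Cr^{-2}\nu(2r)$ on $B_r$, so
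\[
 |w_r(z)-w_r(0)|^2\leq C\nu(2r).
\]
Finally,
\[
 \frac1{|S|}\int_S|w-w_s|\leq r^{-N}s\,\|\nabla w\|_{L^1(B_{1/2})}\leq Cr .
\]
By \eqref{lelong}, all three errors tend to zero.
\end{proof}

The lemma does not assert that $w_r(0)$ converges, and we will not need this.

We return to $\pi:X\to Y$.

\begin{defn}
Let $u$ be a measurable function on $X$ and let $y\in Y$. A number $a$ is a \emph{thick value} of $u$ at $y$ if, for some $N$ and all sufficiently small $r>0$, the set
\[
 E_r(a)=\{x\in X:\ |\pi(x)-y|<r,\ |u(x)-a|<r\}
\]
has $dV$-measure at least $r^N$.
\end{defn}

\begin{prop}\label{finite}
Let $\Phi$ be a bounded $\pi^*\omega_Y$-plurisubharmonic function, and let $u\in W^{1,2}(X)\cap L^\infty(X)$ satisfy
\begin{equation}\label{dom}
 \im\,\de u\wedge\db u\leq\pi^*\omega_Y+\ddbar\Phi .
\end{equation}
Then $u$ has only finitely many thick values at each point of $Y$.
\end{prop}

\begin{proof}
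Fix $y\in Y$. By the local parametrization theorem, there are a neighborhood $U$ of $y$ and a finite branched covering $q:U\to B_1\subseteq\CC^m$, of some degree $k$, with $q(y)=0$. We may assume that $\omega_Y=\ddbar h$ on $U$ with $h$ bounded. The map
\[
 P=q\circ\pi:\pi^{-1}(U)\to B_1
\]
is proper. Outside a proper analytic set $\Sigma\subseteq B_1$ it is a submersion whose fibers have exactly $k$ connected components. We will show that there are at most $k$ thick values.

\emph{Step 1: descent to $B_1$.} Let $B'\subseteq B_1\setminus\Sigma$ be a small ball, and let $W_1,\dots,W_k$ be the components of $P^{-1}(B')$. The plurisubharmonic function $h\circ\pi+\Phi$ is constant on the compact connected fibers of $W_l\to B'$. So on $W_l$ it equals $v^l\circ P$, with $v^l$ plurisubharmonic. By \eqref{dom}, the derivatives of $u$ along these fibers vanish. Thus $u=u^l\circ P$ almost everywhere on $W_l$, where $u^l\in W^{1,2}_{\mathrm{loc}}(B')$ and
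\[
 \im\,\de u^l\wedge\db u^l\leq\ddbar v^l .
\]

Let $v=\sum_lv^l$, and let $w^1\leq\dots\leq w^k$ be the numbers $u^1,\dots,u^k$ arranged in increasing order. These functions do not depend on the labelling of the $W_l$, so they are defined on all of $B_1\setminus\Sigma$. The function $v$ is bounded and extends plurisubharmonically to $B_1$. Each $w^i$ is locally built from the $u^l$ by maxima and minima. It therefore lies in $W^{1,2}_{\mathrm{loc}}(B_1\setminus\Sigma)$, and at almost every point its gradient is that of some $u^l$. Hence
\begin{equation}\label{branches}
 \im\,\de w^i\wedge\db w^i\leq\ddbar v
\end{equation}
outside $\Sigma$. In particular $|\nabla w^i|^2$ is locally integrable on $B_1$. Since $w^i$ is bounded and $\Sigma$ has real codimension at least two, $w^i\in W^{1,2}_{\mathrm{loc}}(B_1)$, and \eqref{branches} holds on $B_1$.

\emph{Step 2: comparison of measures.} Write $P^*(d\lambda)\wedge\omega_X^{n-m}=J\,dV$, where $d\lambda$ is the Lebesgue volume form. The fibers over $B_1\setminus\Sigma$ all have the same volume, so $\int_{P^{-1}(S)}J\,dV=C|S|$. Locally $J$ is comparable to a sum of squared moduli of holomorphic functions which are not all identically zero. So $J^{-\epsilon}$ is integrable on $P^{-1}(B_{1/2})$ for some $\epsilon>0$. With $\gamma=\epsilon/(1+\epsilon)$, H\"older's inequality gives
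\begin{equation}\label{measure}
 \int_{P^{-1}(S)}dV\leq C|S|^\gamma\qquad\text{for }S\subseteq B_{1/2}.
\end{equation}

\emph{Step 3: counting.} Choose $L\geq1$ so that $|q(y')|\leq L|y'-y|$ near $y$. Let $a$ be a thick value. For small $r$, the set $E_r(a)$ is contained, up to a null set, in $P^{-1}(S_1\cup\dots\cup S_k)$, where
\[
 S_i=\{z\in B_{Lr}:\ |w^i(z)-a|<r\}.
\]
By \eqref{measure}, some $S_i$ has measure at least $(Lr)^{N'}$, with $N'$ independent of $r$. The mean of $w^i$ over this set is within $r$ of $a$. So Lemma \ref{euclid} and \eqref{branches} give
\[
 \min_{1\leq i\leq k}\big|a-w^i_{Lr}(0)\big|\to0\qquad\text{as }r\to0 .
\]
The $k$ numbers $w^i_{Lr}(0)$ do not depend on $a$. If there were $k+1$ distinct thick values, then for small $r$ two of them would be arbitrarily close to the same one of these numbers. This is impossible.
\end{proof}

\section{Convergence of the distance functions}

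Let $\omega_j$ be as in Theorem \ref{seq}, and write $X_j=X_{\omega_j}$ and $d_j=d_{\omega_j}$.

\begin{lem}\label{lip}
Let $u_j:X_j\to\RR$ be uniformly bounded and $1$-Lipschitz for $d_j$. Along a subsequence, there is a continuous function $\bar u$ on $Y$ with $\sup_{X_j}|u_j-\bar u\circ\pi|\to0$.
\end{lem}

\begin{proof}
Write $\omega_j=\theta_j+\ddbar\varphi_j$ as in Definition \ref{adm}, with $\sup\varphi_j=0$. By Theorem \ref{kol}, the $\varphi_j$ are uniformly bounded. Choose smooth forms $\theta_j'\in[\omega_j]$ converging smoothly to $\pi^*\omega_Y$. Then $\theta_j-\theta_j'=\ddbar\psi_j$, where $\psi_j$ has mean zero and uniformly bounded Laplacian, and so is uniformly bounded. Along a subsequence, therefore,
\[
 \omega_j\to\pi^*\omega_Y+\ddbar\Phi
\]
weakly, with $\Phi$ bounded and $\pi^*\omega_Y$-plurisubharmonic.

We have $\im\,\de u_j\wedge\db u_j\leq\omega_j$ on $X_j$, whose complement is analytic. So the $u_j$ are bounded in $W^{1,2}(X,\omega_X)$. Passing to a subsequence, they converge weakly in $W^{1,2}$ and strongly in $L^2$ to a bounded function $u$ satisfying \eqref{dom}. We may also assume that the closures of the sets
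\[
 \{(\pi(x),u_j(x)):x\in X_j\}\subseteq Y\times\RR
\]
converge in the Hausdorff sense to a compact set $K$. Every slice $K_y=\{a:(y,a)\in K\}$ is nonempty, because $\pi(X_j)$ is dense.

First, \emph{$K_y$ is finite.} Let $a\in K_y$, and choose $x_j\in X_j$ with $\pi(x_j)\to y$ and $u_j(x_j)\to a$. Given $0<r<1$, put $\rho=(r/4A)^A$. By condition (d), for large $j$,
\[
 B_{\omega_j}(x_j,\rho)\subseteq\{x:\ |\pi(x)-y|<r,\ |u_j(x)-a|<r/2\}.
\]
This ball has $dV$-measure at least $c\rho^N$ by Proposition \ref{noncollapse}. Since $u_j\to u$ in measure, $E_r(a)$ also has measure at least $c\rho^N$. So $a$ is a thick value of $u$ at $y$, and Proposition \ref{finite} applies.

Second, \emph{$K_y$ is an interval.} Suppose that $a<b<a'$ with $a,a'\in K_y$, and let $U$ be a connected open neighborhood of $y$. Since $\pi$ is proper with connected fibers, $\pi^{-1}(U)$ is a connected complex manifold. It remains connected after a proper analytic subset is removed. For large $j$, the continuous function $u_j$ takes values on both sides of $b$ on $\pi^{-1}(U)\cap X_j$, and so it takes the value $b$ there. Hence $K$ meets $\overline U\times\{b\}$. Shrinking $U$ gives $b\in K_y$.

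Thus each $K_y$ is a single point $\bar u(y)$. The function $\bar u$ is continuous because its graph is compact, and the Hausdorff convergence gives the uniform convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seq}]
Suppose that, along some subsequence, $x_j,x_j'\in X_j$ satisfy $|\pi(x_j)-\pi(x_j')|\to0$. We claim that
\begin{equation}\label{equi}
 d_j(x_j,x_j')\to0 .
\end{equation}
The functions $u_j=d_j(x_j,\cdot)$ are uniformly bounded by Proposition \ref{noncollapse}. By Lemma \ref{lip}, every subsequence has a further subsequence along which
\[
 d_j(x_j,x_j')=u_j(x_j')-u_j(x_j)=\bar u(\pi(x_j'))-\bar u(\pi(x_j))+o(1)\to0 .
\]
This proves the claim.

Pass to a subsequence along which the closures of the sets $\{(\pi(x),\pi(x'),d_j(x,x'))\}$ converge in the Hausdorff sense in $Y\times Y\times\RR$. By \eqref{equi} and the triangle inequality, the limit is the graph of a function $d$ on $Y\times Y$. As before, $d$ is continuous and the convergence is uniform. So $d$ is a pseudometric, and condition (d) gives $|y-y'|\leq A\,d(y,y')^{1/A}$. Therefore $d$ is a metric inducing the topology of $Y$.
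\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi:X\to Y$ be a projective resolution which is an isomorphism over $Y_{\mathrm{reg}}$. Then $X$ is K\"ahler, and the fibers are connected because $Y$ is normal. The function $J=\pi^*\omega_Y^n/dV$ is bounded, so $(f\circ\pi)J\in L^p(dV)$. Hence $\pi^*\omega$ is admissible, with smooth locus $\pi^{-1}(Y^\circ)$. Apply Theorem \ref{seq} to the constant sequence. It shows that the length distance on $Y^\circ$ is the restriction of a metric $d$ inducing the topology of $Y$. Since $Y$ is compact and $Y^\circ$ is dense, $(Y,d)$ is the completion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{isolated}]
We use the same resolution, with exceptional set $E$. The solution is smooth on $Y_{\mathrm{reg}}$ \cite{EGZ}, so only condition (d) needs proof. Since $\log J$ is quasi-plurisubharmonic, the standard Laplacian estimate with a logarithmic barrier along $E$ gives
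\[
 \tr_{\omega_X}\pi^*\omega\leq C\,\mathrm{dist}_{\omega_X}(\cdot,E)^{-C}
\]
(see \cite[Section 3]{EGZ} or \cite[Appendix B]{BBEGZ}). By \L ojasiewicz's inequality, $J$ is bounded below by a power of the distance to $E$. The equation then bounds the least eigenvalue from below, and we get
\[
 \omega\geq c\,\mathrm{dist}(\cdot,Y_{\mathrm{sing}})^{2N}\omega_Y
\]
for some $N$.

Let $\delta=|y-y'|$ be small. As $Y_{\mathrm{sing}}$ is finite, one of the two points, say $y$, has distance at least $\delta/2$ from it. Any path from $y$ to $y'$ must leave the ball of radius $\delta/4$ about $y$, and so has $\omega$-length at least $c\,\delta^{N+1}$. For larger $\delta$ we apply this to an initial segment of the path. This proves (d).
\end{proof}

\section{Estimates along the conical K\"ahler-Ricci flow}

Let $\omega_0$ be a smooth K\"ahler form in the initial class. Let $\sigma_i$ be a section defining $D_i$, with a Hermitian norm satisfying $|\sigma_i|\leq1$, and put $e^{\ell}=\prod_i|\sigma_i|^{2\beta_i}$. Set
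\[
 \widehat\omega_t=\Big(1-\frac tT\Big)\omega_0+\frac tT\,\pi^*\omega_Y .
\]
For a suitable smooth volume form $\Omega$, the flow \eqref{flow} is $\omega(t)=\widehat\omega_t+\ddbar\varphi$, where
\begin{equation}\label{ma}
 \dot\varphi=\log\frac{\omega(t)^n}{e^{-\ell}\,\Omega}\qquad\text{on }X\setminus D .
\end{equation}
By a solution we mean a function $\varphi$, smooth on $(X\setminus D)\times[0,T)$, such that on each interval $[0,T']$ with $T'<T$, $\varphi$ is bounded and $\omega(t)$ is uniformly equivalent to a fixed cone metric with angles $2\pi(1-\beta_i)$. The solutions of Shen \cite{Shen} studied in \cite{E} have these properties. In particular, $\dot\varphi$ and $\tr_\omega\omega_0$ are bounded on each $[0,T']$. The metric space $(X,\omega(t))$ is the completion of $(X\setminus D,\omega(t))$.

Write $\Box=\de_t-\Delta_{\omega(t)}$. On $[0,T']$ we have $\Box(\ell-\Lambda t)<0$ for $\Lambda$ large, and $\ell\to-\infty$ along $D$. By adding a small multiple of this barrier, we see that the maximum principle holds on $X\setminus D$ for subsolutions which are bounded above on each $[0,T']$.

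The following estimates are conical versions of standard ones (compare \cite{SoWe,Shen}).

\begin{lem}\label{flowest}
There is a constant $C$ such that, for all $t\in[0,T)$,
\[
 |\varphi|\leq C,\qquad\dot\varphi\leq C,\qquad\omega(t)\geq C^{-1}\pi^*\omega_Y .
\]
Moreover, $\omega(t)$ converges in $C^\infty_{\mathrm{loc}}(X\setminus(D\cup E))$ to a K\"ahler metric $\omega_T$.
\end{lem}

\begin{proof}
Let $\mu_0$ be the probability measure proportional to $e^{-\ell}\Omega$. It has an $L^p$ density for some $p>1$. By Jensen's inequality,
\[
 \frac d{dt}\int\varphi\,d\mu_0\leq\log\int e^{\dot\varphi}d\mu_0\leq C .
\]
Since $\varphi$ is $C\omega_0$-plurisubharmonic, $\sup\varphi\leq\int\varphi\,d\mu_0+C\leq C$.

Put $U=(T-t)\dot\varphi+\varphi+nt$ and $S=\tr_\omega\pi^*\omega_Y$. Differentiating \eqref{ma} gives
\[
 \Box(t\dot\varphi-\varphi-nt)=-\tr_\omega\omega_0\leq0,\qquad\Box U=S\geq0 .
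\]
The first inequality, together with the bound on $[0,T/2]$, gives $\dot\varphi\leq C$. The second gives $U\geq-C$. It follows that $|U|+|\varphi|\leq C$.

The form $\omega_Y$ is locally the restriction of an ambient K\"ahler form. The parabolic Schwarz lemma therefore gives $\Box\log S\leq C_1S$ wherever $S>0$. So $\log S-C_1U$ is a subsolution, and $S\leq C$.

The null locus of $[\pi^*\omega_Y]$ is $E$. By Collins-Tosatti \cite{CT}, this class contains a K\"ahler current with analytic singularities exactly along $E$. Add a small multiple of $\ell$ to its potential. We obtain $\psi\leq0$, smooth on $X\setminus(D\cup E)$ and tending to $-\infty$ along $D\cup E$, with $\pi^*\omega_Y+\ddbar\psi\geq c\,\omega_0$. Then
\[
 \Box(U-\psi)\geq c\,\tr_\omega\omega_0,\qquad\Box\log\tr_\omega\omega_0\leq C\,\tr_\omega\omega_0 .
\]
For large $B$, the maximum principle applied to $\log\tr_\omega\omega_0-B(U-\psi)$ yields $\omega(t)\geq C^{-1}e^{B\psi}\omega_0$. Since $\dot\varphi\leq C$, the metrics $\omega(t)$ are uniformly equivalent to $\omega_0$ on compact subsets of $X\setminus(D\cup E)$. The interior estimates of \cite{ShWe} then bound all their derivatives there. Finally, $\varphi-Ct$ is bounded and decreasing in $t$, so the limit exists.
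\end{proof}

\begin{proof}[Proof of Theorem \ref{flowthm}]
The volumes $\int\widehat\omega_t^n$ are bounded away from zero. Lemma \ref{flowest} gives $\omega(t)^n\leq Ce^{-\ell}\Omega$ and $\omega(t)\geq C^{-1}\pi^*\omega_Y$. The same holds for $\omega_T$, which has a bounded potential. So all these currents are $(p,A)$-admissible for fixed $p$ and $A$. Theorem \ref{seq}, applied to the constant sequence $\omega_T$, gives (\textit{i}). Applied to $\omega(t_j)$, it gives (\textit{ii}).

For (\textit{iii}), identify $\overline X$ with $Y$, and let $d$ be any limit metric from (\textit{ii}). It suffices to show that $d=d_T$. Smooth convergence along fixed paths gives $d\leq d_T$ on a dense set, and hence everywhere.

Conversely, let $\pi(D\cup E)=\{y_1,\dots,y_k\}$ and $\epsilon>0$. By (\textit{i}), there are disjoint closed neighborhoods $N_i$ of the $y_i$ with $d_T$-diameter less than $\epsilon$. Take a path in $X\setminus D$ from $x$ to $x'$. When its image first meets some $N_i$, discard the portion up to its last visit to that $N_i$, and continue in the same way. At most $k$ portions are discarded. The rest lies in a fixed compact subset of $X\setminus(D\cup E)$, where $\omega(t)\to\omega_T$ uniformly. Thus
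\[
 d_T(\pi(x),\pi(x'))\leq(1+o(1))\,d_{\omega(t)}(x,x')+k\epsilon\qquad\text{as }t\to T^- .
\]
Letting $t=t_j\to T^-$ and then $\epsilon\to0$ gives $d_T\leq d$.
\end{proof}

\section{Further examples}

The conjectural picture in \cite[Section 7]{E} predicts that the curves contracted at a singular time are disjoint. The Hodge index theorem forces this for $(-1)$-curves, but not for curves of lower self-intersection.

\begin{prop}\label{chain}
For every cone angle in $(0,2\pi)$, there is a conical K\"ahler-Ricci flow on a surface which contracts two intersecting curves to a point at its first singular time.
\end{prop}

\begin{proof}
Let $Y$ be a smooth compact K\"ahler surface. Blow up a point, and then a point of the exceptional curve. The resulting map $\pi:X\to Y$ has exceptional curves with $E_1^2=-2$, $E_2^2=-1$ and $E_1\cdot E_2=1$. For $D=\beta E_1$ with $0<\beta<1$,
\[
 (K_X+D)\cdot E_1=-2\beta<0,\qquad(K_X+D)\cdot E_2=\beta-1<0 .
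\]
So $[\pi^*\omega_Y]-2\pi T(K_X+D)$ is a K\"ahler class for small $T>0$. By \cite{Shen}, the flow from a model cone metric in this class exists as long as its class is K\"ahler, that is, on $[0,T)$. Theorem \ref{flowthm}(\textit{iii}) now applies.
\end{proof}

In Lemma \ref{euclid}, boundedness of the potential entered only through \eqref{lelong}. That limit just fails for $v=-\log\log\frac1{|z|}$. Our last example shows that Theorem \ref{main} itself fails at this order of growth.

\begin{prop}
There are a normal projective surface $Y$ and a K\"ahler metric $\omega\geq\omega_Y$ on $Y_{\mathrm{reg}}$, with $\omega^2/\omega_Y^2\in L^p(\omega_Y^2)$ for some $p>1$, such that at each singular point $y_0$:
\begin{enumerate}[(i)]
\item $\omega\leq\ddbar v$ near $y_0$, where $|v(y)|\leq C\log\log\frac1{|y-y_0|}$;
\item the set of points of the metric completion lying over $y_0$ maps onto a circle.
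\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma$ be a principal congruence subgroup of level at least $3$ in the Hilbert modular group of a real quadratic field. Let $Y$ be the Baily-Borel compactification of $\Gamma\backslash\mathbb H^2$. Its singular points are the cusps, whose structure we recall from \cite[Chapters I and II]{vdG}.

Write $b_i=\mathrm{Im}\,z_i$ and $L=\sqrt{b_1b_2}$. A punctured neighborhood of a cusp $y_0$ is the quotient of $\{L>L_0\}$ by a lattice of real translations and a map $(z_1,z_2)\mapsto(\varepsilon z_1,\varepsilon^{-1}z_2)$ with $\varepsilon>1$. The forms $\eta_i=\im\,dz_i\wedge d\bar z_i/b_i^2$ are closed and $\Gamma$-invariant. We take
\[
 \omega=\omega_Y+\eta_2 .
\]

A holomorphic function vanishing at $y_0$ has a Fourier series with totally positive frequencies, and so is $O(e^{-cL})$. By Cauchy's estimate,
\begin{equation}\label{decay}
 |y-y_0|\leq Ce^{-cL},\qquad\omega_Y\leq Ce^{-cL}(\eta_1+\eta_2).
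\end{equation}
If $h$ is a local potential of $\omega_Y$, then $v=h-4\log(b_1b_2)$ satisfies (\textit{i}).

On Hirzebruch's resolution, let $s$ be a local equation of the reduced exceptional cycle. Then $L$ is comparable to $-\log|s|$, and $\eta_1\wedge\eta_2\leq C|s|^{-2}dV$. So \eqref{decay} gives $\omega^2\leq C|s|^{-2+\delta}dV$ for some $\delta>0$, and $\omega^2/dV$ lies in $L^{p'}(dV)$ for some $p'>1$. A small negative power of $\omega_Y^2/dV$ is integrable. By H\"older's inequality, $\omega^2/\omega_Y^2\in L^p(\omega_Y^2)$ for some $p>1$.

Since $\omega\geq\omega_Y$, the completion maps continuously to $Y$, and short paths starting close to $y_0$ stay in the cusp neighborhood. Since $\omega\geq\eta_2$, the map
\[
 \lambda=\log b_2\in\RR/(\log\varepsilon)\mathbb Z
\]
has bounded gradient on that neighborhood. It therefore extends continuously to the points of the completion over $y_0$. Now fix $z_2$ and $\mathrm{Re}\,z_1$, and let $b_1\to\infty$. The form $\eta_2$ vanishes along this ray, so by \eqref{decay} the ray has finite length. Its endpoint lies over $y_0$, and there $\lambda=\log b_2$ can be prescribed arbitrarily. This proves (\textit{ii}).
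\end{proof}

Two questions are left open. We do not know whether the distance function still extends continuously to $Y$ when condition (d) is dropped. Nor do we know whether the $L^p$ bound can be relaxed to the entropy bound of \cite{GPSS2}.

\end{document}
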